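\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Dd}{\mathcal D}
\newcommand{\sM}{\mathscr M}
\newcommand{\tM}{\widetilde{\mathscr M}}
\newcommand{\hM}{\widehat{\mathscr M}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sH}{\mathsf H}
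\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\bp}{\bar\partial}
\newcommand{\git}{/\!\!/}
\newcommand{\re}{\operatorname{Re}}

\title{Resolving the nonabelian Hodge correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a compact Riemann surface and a complex semisimple group, the nonabelian Hodge correspondence is a homeomorphism of singular moduli spaces which is real analytic on the stable locus. We determine its behavior at all other points. The harmonic metric extends real analytically to Kirwan's partial desingularization, and the correspondence extends to a real analytic diffeomorphism between the real oriented blow-ups of the two desingularizations. We also prove a Hitchin--Kobayashi correspondence for one-parameter families: harmonic metrics extend across the central fiber exactly when the family is polystable to all orders. As an application, the conformal limit and the upward conformal limit have convergent expansions without any stability assumption on the limiting fixed point.
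\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus at least two and let $G$ be a connected complex semisimple group. The moduli space $\Mm_\sH$ of $G$-Higgs bundles and the moduli space $\Mm_\dR$ of flat $G$-connections are the fibers over $0$ and $1$ of the moduli space $\Mm_\Hod\to\C$ of $\lambda$-connections. A polystable Higgs bundle $(\bp,\Phi)$ carries a harmonic metric $h$ \cite{Hi,Si1}, and this defines a map
\begin{equation}\label{tau}
\tau:\Mm_\sH\times\C\longrightarrow\Mm_\Hod,\qquad
([(\bp,\Phi)],\lambda)\longmapsto[(\lambda,\ \bp+\lambda\Phi^{*_h},\ \lambda\partial^h+\Phi)].
\end{equation}
Its value at $\lambda=1$ is the nonabelian Hodge correspondence, which is a homeomorphism \cite{Co,Do2,Si3}. The maps $\tau(x,\cdot)$ are the twistor lines.

Near a stable point the harmonic metric is given by the implicit function theorem, so it depends real analytically on the Higgs bundle; see \cite{HSYZ,AR} for recent relative versions. The theory of conformal limits rests on this argument. If $h_R$ is a harmonic metric of $(\bp,R\Phi)$ and $\hbar\in\C^*$, the connection
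\begin{equation}\label{DR}
D_{R,\hbar}=\bp+\partial^{h_R}+\hbar^{-1}\Phi+\hbar R^2\Phi^{*_{h_R}}
\end{equation}
is flat. Gaiotto \cite{Ga} conjectured that it converges to an oper as $R\to0$ on the Hitchin section, and this was proved in \cite{DFKMMN}. Collier and Wentworth \cite{CW} obtained the limit whenever the $\C^*$-limit of the Higgs bundle is stable. Alonso-Garcia \cite{AG} introduced the upward conformal limit $R\to\infty$ on the nilpotent cone, proved its existence when the limit at infinity is stable, and raised the polystable case and the case of general $G$. Kwong \cite{Kw} treated some strictly polystable limits at $R=0$.

The difficulty at a strictly polystable point is not special to $\C^*$-orbits. There the linearized equation has a kernel, and harmonic metrics can degenerate even in a holomorphic family all of whose members are polystable (Example \ref{Ex}). The loss of regularity caused by small eigenvalues is discussed in \cite{AR}. The known local models \cite{GM,Si3,Fa,Ma} describe the singularities in each complex structure separately, but they do not control the harmonic metric, or the regularity of the map from one complex structure to another.

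The main result of this paper is that a classical algebraic construction removes the problem completely. Let $\tM_\Hod$ be Kirwan's partial desingularization \cite{Ki} of the moduli stack of semistable $\lambda$-connections. It is a complex orbifold, it carries a universal family, and the complement of the stable locus is a normal crossing divisor (Lemma \ref{Kirwan}). Let $\hM_\Hod$ be the real oriented blow-up along this divisor, obtained by passing to polar coordinates in each of its local equations. The subscripts $\sH$ and $\dR$ denote the fibers over $0$ and $1$.

\begin{Theorem}\label{MT}
\leavevmode
\begin{enumerate}
\item The harmonic metrics on the stable locus extend to a real analytic family of harmonic metrics on the universal bundle over $\tM_\Hod$.
\item The restriction of $\tau$ to the stable locus extends to a real analytic diffeomorphism of orbifolds with corners
\[
\hM_\sH\times\C\xrightarrow{\ \sim\ }\hM_\Hod .
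\]
In particular, the nonabelian Hodge correspondence extends to a real analytic diffeomorphism $\hM_\sH\cong\hM_\dR$.
\end{enumerate}
\end{Theorem}

The reason for the real blow-up is visible at the origin of a quaternionic vector space. The complex blow-ups for different complex structures collapse different Hopf fibrations of one and the same sphere. Tensors, on the other hand, already extend to the complex blow-up.

\begin{Corollary}\label{forms}
The hyperk\"ahler metric, the three K\"ahler forms, the energy $\|\Phi\|^2$ and the traces of the holonomy of the flat connection extend real analytically to both $\tM_\sH$ and $\tM_\dR$.
\end{Corollary}

Next we characterize the one-parameter families whose harmonic metrics do not degenerate. Let $\Ee$ be a holomorphic family of $\lambda$-connections over a disc with coordinate $t$, where $\lambda$ may depend on $t$. For $G=\SL(n,\C)$, call $\Ee$ \emph{polystable to all orders} if $\Ee_0$ is semistable and, for every $k\ge1$, every invariant subbundle of degree zero of $\Ee/t^k\Ee$ has an invariant complement. Here subbundles are taken on $X\times\operatorname{Spec}\C[t]/(t^k)$. The condition for $k=1$ is the polystability of $\Ee_0$.

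\begin{Theorem}\label{MT2}
The following are equivalent.
\begin{enumerate}
\item Near $t=0$, the fibers $\Ee_t$ have harmonic metrics depending real analytically on $t$.
\item For some sequence $t_j\to0$ with $t_j\ne0$, there are harmonic metrics on $\Ee_{t_j}$ which converge smoothly to a metric.
\end{enumerate}
For $G=\SL(n,\C)$ they are also equivalent to:
\begin{enumerate}
\item[(3)] $\Ee$ is polystable to all orders.
\end{enumerate}
\end{Theorem}

The same statement holds for Hermitian--Einstein metrics on any compact K\"ahler manifold (Theorem \ref{Kahler}). Such families always exist after a base change, which gives an analytic refinement of semistable reduction.

\begin{Theorem}\label{MT3}
Let $\gamma$ be a holomorphic map from a disc to $\Mm_\Hod$. There is $m\geq1$ such that, near $0$, the map $t\mapsto\gamma(t^m)$ classifies a holomorphic family with real analytic harmonic metrics. For $G=\SL(n,\C)$ and given $m$, the germ of this family is unique up to isomorphism.
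\end{Theorem}

Thus, along any holomorphic curve, the nonabelian Hodge correspondence is a convergent series in $t^{1/m}$ and $\bar t^{1/m}$. No logarithms occur, in contrast with the iterated logarithms of the Yang--Mills flow \cite{HKKP}. For a $\C^*$-orbit we obtain the following.

\begin{Corollary}\label{MT4}
Let $(\bp,\Phi)$ be any polystable $G$-Higgs bundle. There is $m\ge1$ such that, for every $\hbar\in\C^*$, the point $[D_{R,\hbar}]\in\Mm_\dR$ is a holomorphic function of $R^{2/m}$ near $R=0$. If $\Phi$ is nilpotent, it is also a holomorphic function of $R^{-2/m}$ near $R=\infty$. In particular, the conformal limit and the upward conformal limit exist in $\Mm_\dR$.
\end{Corollary}

\begin{Remark}
The reduction of a gauge theoretic equation to a finite dimensional moment map is a standard device; see \cite{Sz,BS,CT}. The use of the Kempf--Ness theorem to select a metric at the limit point appears in \cite[Lemma 4.1]{Kw}. Zero sets of moment maps were desingularized symplectically in \cite{MS}, and compact group actions were resolved by real blow-ups in \cite{AM}. Kirwan's construction was worked out for rank two Higgs bundles in \cite{KY}, and related iterated blow-ups define the filtrations of \cite{IN}. The step that we add concerns a real analytic invariant K\"ahler potential. After one blow-up, it is the sum of a function constant on complex orbits and $|f|^2$ times a new potential, where $f$ is the equation of the exceptional divisor. This allows the implicit function theorem to be applied once for each blow-up.
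\end{Remark}

The paper is organized as follows. Section \ref{S2} reviews harmonic metrics, the Hodge slice and Kirwan's construction. Section \ref{S3} solves the finite dimensional problem. In Section \ref{S4} we transfer the solution to Hitchin's equations and prove Theorems \ref{MT2} and \ref{MT3}. Section \ref{S5} contains the proofs of Theorem \ref{MT} and of the two corollaries.

\medskip
\textit{AI statement}. This paper was researched and written by an AI system.

\section{Background}\label{S2}

\subsection{$\lambda$-connections and harmonic metrics}

A metric on a smooth principal $G$-bundle $P$ is a reduction to a maximal compact subgroup. We write $\Omega^i$ for the forms with values in the adjoint bundle $\fg_P$. A $\lambda$-connection is written as one operator $\DD=\bp_E+\nabla_\lambda$ satisfying $\DD^2=0$.

A \emph{harmonic bundle} is a Higgs bundle with a metric solving Hitchin's equation. It has operators
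\[
D''=\bp+\Phi,\qquad D'=\partial+\Phi^*,\qquad \DD_\lambda=D''+\lambda D',
\]
and $\DD_\lambda$ is the $\lambda$-connection in (\ref{tau}). A metric on a $\lambda$-connection is \emph{harmonic} if it arises in this way. Such a metric exists if and only if the $\lambda$-connection is polystable, and any two differ by an automorphism \cite{Si2,Si4}. A polystable object is \emph{stable} if its automorphism group is finite; its harmonic metric is then unique. The K\"ahler identities $(D'')^*=-i[\Lambda,D']$ and $(D')^*=i[\Lambda,D'']$ give, for $\zeta\in\Omega^0$,
\begin{equation}\label{KI}
(D'')^*\DD_\lambda\zeta=(D'')^*D''\zeta,\qquad
\|\DD_\lambda\zeta\|^2=(1+|\lambda|^2)\|D''\zeta\|^2 .
\end{equation}

Fix a harmonic bundle with metric $h_0$. Every $\lambda$-connection on $P$ has the form $\DD_\lambda+a$ with $a\in\Omega^1$, and a gauge transformation acts by $g\cdot a=\mathrm{Ad}_ga-(\DD_\lambda g)g^{-1}$. The moment map of the unitary gauge group for the $L^2$ metric is the hermitian section $m_\lambda(a)$ defined by
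\[
\langle m_\lambda(a),\eta\rangle=2\langle[\eta,a],a\rangle-4\re\langle\DD_\lambda\eta,a\rangle
\qquad(\eta\in\Omega^0\text{ hermitian}).
\]
For $b=\beta+\varphi$, with parts of type $(0,1)$ and $(1,0)$, put $b^\star=\varphi^*-\beta^*$. The substitution
\begin{equation}\label{ab}
a=b+\lambda b^\star,\qquad b=(a-\lambda a^\star)/(1+|\lambda|^2)
\end{equation}
is a hyperk\"ahler rotation \cite{Hi}. It turns Hitchin's equations for $D''+b$ into the equations $(\DD_\lambda+a)^2=0$ and $m_\lambda(a)=0$. So the metric $g^*h_0$ is harmonic for a $\lambda$-connection $\DD_\lambda+a$ exactly when $m_\lambda(g\cdot a)=0$.

Donaldson's functional \cite{Do1,Si1} is the Kempf--Ness function $\Dd_\lambda(a,g)$ of this action. It is defined for all $a\in\Omega^1$, depends on $g$ only through the metric $g^*h_0$, and satisfies
\begin{equation}\label{Don}
\tfrac{d}{ds}\big|_{s=0}\Dd_\lambda(a,e^{s\eta}g)=\langle m_\lambda(g\cdot a),\eta\rangle,\qquad
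\Dd_\lambda(a,g_1g_2)=\Dd_\lambda(a,g_2)+\Dd_\lambda(g_2\cdot a,g_1).
\end{equation}

We fix an arbitrary large integer $d$ and complete one-forms in $L^2_d$, and metrics and gauge transformations in $L^2_{d+1}$. Throughout, $S$ is either a complex manifold or a real analytic manifold with corners. A map on $S$ is called \emph{analytic} if it is holomorphic in the first case and real analytic in the second. A \emph{family} over $S$ is given locally by an analytic map $s\mapsto(\lambda(s),a(s))$ with $(\DD_{\lambda(s)}+a(s))^2=0$. A family of metrics is real analytic if it is so as a map to the Banach manifold of metrics.

\subsection{The Hodge slice}

The automorphism group $H$ of $\DD_\lambda$ does not depend on $\lambda$. It is the complexification of its unitary subgroup $K$, it commutes with $D'$ and $D''$, and its Lie algebra is $\fh=\ker D''\subset\Omega^0$. The space $V\subset\Omega^1$ of harmonic one-forms is a symplectic representation of $H$. Its moment map sends $v$ to the harmonic part of $\frac12[v,v]$, and we denote the zero fiber by $Z$. If $\Gamma$ is the Green's operator, the equation
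\begin{equation}\label{kappa}
\kappa(v)=v-\tfrac12(D'')^*\Gamma[\kappa(v),\kappa(v)]
\end{equation}
defines a holomorphic map $\kappa$ from a ball in $V$ to $\Omega^1$. Each term of its power series is $H$-equivariant. The next statement is the standard local model; see \cite{GM,Si3,CW,Fa}.

\begin{Proposition}\label{slice}
Let $\lambda_0\in\C$.
\begin{enumerate}
\item For small $v$, the operator $\DD_\lambda+\kappa(v)$ is a $\lambda$-connection if and only if $v\in Z$.
\item A family with fiber $\DD_{\lambda_0}$ at $s_0$ is taken near $s_0$, by an analytic gauge transformation equal to $1$ at $s_0$, to $\DD_{\lambda(s)}+\kappa(v(s))$, where $v:(S,s_0)\to(Z,0)$ is analytic.
\item Near $(\lambda_0,0)$, the space $\C\times Z$ is equivariantly isomorphic to a Luna slice of the moduli stack. In particular, $\C\times Z\git H$ is a local model for $\Mm_\Hod$.
\end{enumerate}
\end{Proposition}

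\begin{proof}
By the K\"ahler identities $\kappa(v)-v$ is $D'$-exact. So $\DD_\lambda\kappa(v)=D''\kappa(v)$, and $(\DD_\lambda+\kappa(v))^2$ is the harmonic part of $\frac12[\kappa(v),\kappa(v)]$, which is that of $\frac12[v,v]$. This gives (1). By (\ref{KI}) and the implicit function theorem, a holomorphic gauge fixing puts any small $a$ in $\ker(D'')^*=\ker D'$. A small solution of $(\DD_\lambda+a)^2=0$ in this kernel is the image under $\kappa$ of its harmonic part, which gives (2). Finally, a Luna slice \cite{Lu} and $\C\times Z$ are both equivariant semiuniversal deformations, and the gauge fixing is $K$-equivariant, so it identifies them.
\end{proof}

We call $v$ a \emph{Kuranishi germ} of the family. Write $L_v:\fh\to V$ for the map $\zeta\mapsto\zeta v$. By the equivariance of $\kappa$, on $\Omega^0=\fh\oplus\fh^\perp$ we have
\begin{equation}\label{fact}
\DD_\lambda+\kappa(v)=J_{\lambda,v}\circ(L_v\oplus1),\qquad
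J_{\lambda,v}(\dot v,\zeta)=-d\kappa_v(\dot v)+(\DD_\lambda+\kappa(v))\zeta .
\end{equation}
The operator $J_{\lambda,v}:V\oplus\fh^\perp\to\Omega^1$ is holomorphic in $(\lambda,v)$. It is split injective at $v=0$, hence for small $v$.

Define the \emph{singular values} of a $\lambda$-connection $\DD$ by the min-max principle for $\|\DD\zeta\|_{L^2}/\|\zeta\|_{L^2_1}$. They change by bounded factors under bounded changes of gauge and of metric. By (\ref{fact}), the lowest $\dim H$ singular values of $\DD_\lambda+\kappa(v)$ are comparable to those of $L_v$. Here and below, two functions are \emph{comparable} if each is bounded by a constant multiple of the other.

\subsection{Kirwan's partial desingularization}\label{KP}

For a representation $V$ of a reductive group $H$, we always write
\[
V=V'\oplus V'',
\]
where $V'$ is the subspace fixed by the identity component $H^0$ and $V''$ is its invariant complement. The \emph{null cone} is the set of vectors whose orbit closure contains $0$.

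The stack $\sM_\Hod$ of semistable $\lambda$-connections is a quotient stack with good moduli space $\Mm_\Hod$ \cite{Si3,Si4}. Its stable points are dense: this is known for $\lambda=1$ \cite{Li}, and follows for all $\lambda$ from Proposition \ref{slice}. Kirwan's construction \cite{Ki}, extended to singular spaces in \cite{Re,ER}, repeatedly blows up the locus where the stabilizer has maximal dimension and removes the points which become unstable. It stops at a stack $\tM_\Hod$ with finite stabilizers, whose coarse space is projective and birational over $\Mm_\Hod$.

Each step has the following description. Take a closed point with stabilizer $H$, and embed a slice $Y$ at this point in a representation $V$. If $\dim H$ is not maximal, the step changes nothing near the point. Otherwise it replaces $Y$ by its strict transform in
\begin{equation}\label{chart}
\{(v',f,w)\in V'\times\C\times V'' : w\text{ is not in the null cone}\}/\C^* .
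\end{equation}
Here $\C^*$ scales $f$ and $w$ inversely, and the map to $V$ is $(v',f,w)\mapsto(v',fw)$.

\section{The moment map on an iterated slice}\label{S3}

In this section $H$ is a connected reductive group with maximal compact subgroup $K$, and $V$ is any finite dimensional representation. We use the theorem of Kempf and Ness \cite{KN}. An orbit is closed if and only if it contains a \emph{minimal vector}, that is, a critical point on the orbit of a given $K$-invariant hermitian norm. The stabilizer of a minimal vector is the complexification of its stabilizer in $K$.

\subsection{Admissible germs}

Let $w_0\in V''$ be nonzero with closed orbit. Let $H_1$ be the identity component of its stabilizer, and let $N$ be an $H_1$-invariant complement to $\fh w_0$ in $V''$. Note that $\dim H_1<\dim H$. By the inverse function theorem, an analytic germ $w:(S,s_0)\to(V'',w_0)$ can be written as
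\begin{equation}\label{wn}
w=g\,(w_0+n),\qquad g:(S,s_0)\to(H,1),\quad n:(S,s_0)\to(N,0),
\end{equation}
with $g$ and $n$ analytic. The next definition is by induction on $\dim H$.

\begin{Definition}
An analytic germ $v=(v',v''):(S,s_0)\to(V,0)$ is \emph{admissible} if either $v''\equiv0$, or $v''=fw$ with $f$ and $w$ analytic, such that $w_0=w(s_0)$ is nonzero with closed orbit and, for some choice in (\ref{wn}), the germ $n$ is admissible for $H_1$. We write $f_1=f,f_2,\dots,f_r$ for the functions which occur at the successive stages.
\end{Definition}

Whenever $v''=fw$ and $w$ is written as in (\ref{wn}), we have
\begin{equation}\label{Smith}
L_v=fL_w,\qquad L_w\sim L_n\oplus1 ,
\end{equation}
where $\sim$ denotes equivalence under invertible analytic matrices, up to zero rows. Indeed, choose a complement $\mathfrak c$ to $\fh_1$ in $\fh$. Then $L_{w_0+n}$ is the composition of $L_n\oplus1$ with the isomorphism $N\oplus\mathfrak c\to V''$, $(\dot n,\zeta)\mapsto\dot n+\zeta(w_0+n)$. Consequently, if $v$ is admissible, then $L_v$ is equivalent to a diagonal matrix whose nonzero entries are among the products $f_1\cdots f_i$.

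\begin{Lemma}\label{arcs}
Let $\gamma$ be a holomorphic germ from $(\C,0)$ to $(V\git H,[0])$. There are $m\ge1$ and an admissible germ $v:(\C,0)\to(V,0)$ with $[v(t)]=\gamma(t^m)$.
\end{Lemma}

\begin{proof}
Write $\gamma=(\gamma',\gamma'')$ in $V\git H=V'\times V''\git H$. If $\gamma''$ is constant, take $v=(\gamma',0)$. Otherwise choose homogeneous generators $q_i$ of positive degree for the invariants of $V''$, and put $e=\min_i\operatorname{ord}(q_i\circ\gamma'')/\deg q_i$. After a base change, $e$ is a positive integer. Then $\gamma''=t^e\cdot\delta$, where $\delta$ is a holomorphic germ with $\delta(0)\ne[0]$.

Let $w_0$ lie in the closed orbit over $\delta(0)$, and choose $N$ invariant under the full stabilizer of $w_0$. By Luna's theorem \cite{Lu}, the map $N\git H_1\to V''\git H$, $[n]\mapsto[w_0+n]$, is finite and surjective as a map of germs. After another base change, $\delta$ lifts to $N\git H_1$, and by induction it lifts to an admissible germ $n$. Take $v=(\gamma',t^e(w_0+n))$, with $e$ adjusted for the base changes.
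\end{proof}

\subsection{Critical points of a potential}

\begin{Definition}
A \emph{potential} on $V$ is a real valued, real analytic function $\rho(p,v)$, defined for $v$ near $0$ and for a real parameter $p$ near a point $p_0$ of a Euclidean space, such that $\rho$ is $K$-invariant in $v$ and its Levi form in $v$ at $(p_0,0)$ is positive definite. We denote this form by $|\cdot|^2$. A vector $v$ is \emph{critical} for $\rho(p,\cdot)$ if $\frac{d}{ds}\big|_{s=0}\rho(p,e^{s\zeta}v)=0$ for all $\zeta\in\fh$.
\end{Definition}

\begin{Theorem}\label{FD}
Let $\rho$ be a potential, let $v:(S,s_0)\to(V,0)$ be analytic, and let $p(s)$ be real analytic with $p(s_0)=p_0$.
\begin{enumerate}
\item If $v$ is admissible, there is a real analytic germ $g:S\to H$ such that $g(s)v(s)$ is critical for $\rho(p(s),\cdot)$ for all $s$ near $s_0$.
\item Suppose that $s_j\to s_0$, that $g_j$ is a convergent sequence in $H$, and that $g_jv(s_j)$ is critical for $\rho(p(s_j),\cdot)$. Assume one of the following.
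\begin{enumerate}
\item[(a)] $S$ is a complex disc and $s_j\neq s_0$.
\item[(b)] $S$ is a manifold with corners, the $s_j$ are interior points, and near $s_0$ each singular value of $L_{v(s)}$ is comparable to a monomial in the boundary defining functions.
\end{enumerate}
Then $v$ is admissible. In case {\rm(b)} the functions $f_i$ can be taken to be such monomials.
\end{enumerate}
\end{Theorem}

We prepare the proof with two lemmas, one for the blow-up and one for the passage to a slice. Put $q=(p,v',f)$, with $v'\in V'$ and $f\in\C$, and $q_0=(p_0,0,0)$.

\begin{Lemma}\label{L1}
There is a $K$-invariant real analytic function $\sigma(q,w)$, defined near $\{q_0\}\times V''$, with $\sigma(q_0,w)=|w|^2$ and with the following property. For $f\ne0$, the vector $(v',fw)$ is critical for $\rho(p,\cdot)$ if and only if $w$ is critical for $\sigma(q,\cdot)$.
\end{Lemma}

\begin{proof}
Expand $\rho=\sum_{a,b\ge0}\rho_{a,b}(p,v';v'')$, where $\rho_{a,b}$ is a polynomial of bidegree $(a,b)$ in $(v'',\bar v'')$. The series converges absolutely, and each term is $K$-invariant. The terms with $a=0$ or $b=0$ are holomorphic or antiholomorphic in $v''$, so they are $H$-invariant. They have no effect on which vectors are critical. The sum of the remaining terms at $(v',fw)$ is $|f|^2\sigma(q,w)$, where
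\[
\sigma(q,w)=\sum_{a,b\ge1}f^{a-1}\bar f^{\,b-1}\rho_{a,b}(p,v';w).
\]
This series converges for $w$ in any bounded set and $q$ close to $q_0$. At $q_0$ only the Levi form remains.
\end{proof}

\begin{Lemma}\label{L2}
Let $w_0\in V''$ be a nonzero minimal vector for $|\cdot|^2$, and let $H_1$ and $N$ be as above. Put $K_1=K\cap H_1$, and let $\fm$ be a $K_1$-invariant complement to $i\fk_1$ in $i\fk$. There are a potential $\rho_1(q,n)$ on $N$ for the group $H_1$, and a real analytic map $\xi(q,n)\in\fm$ with $\xi(q_0,0)=0$, with the following property. For $(q,n,\eta)$ near $(q_0,0,0)$ and $\eta\in\fm$, the vector $e^\eta(w_0+n)$ is critical for $\sigma(q,\cdot)$ if and only if $\eta=\xi(q,n)$ and $n$ is critical for $\rho_1(q,\cdot)$.
\end{Lemma}

\begin{proof}
Put $\Psi(q,n,\eta)=\sigma(q,e^\eta(w_0+n))$. As $w_0$ is minimal, $\langle\zeta w_0,w_0\rangle=0$ for all $\zeta\in\fh$. Hence, up to terms of order three,
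\[
\Psi(q_0,n,\eta)=|w_0+n|^2+4\re\langle\eta w_0,n\rangle+2|\eta w_0|^2 .
\]
The Hessian in $\eta$ is positive definite. So $\partial_\eta\Psi=0$ has a unique small solution $\eta=\xi(q,n)$, which is real analytic and $K_1$-equivariant. The function $\rho_1(q,n)=\Psi(q,n,\xi(q,n))$ is then real analytic and $K_1$-invariant.

To compute its Levi form, note that the products $\langle\eta w_0,\eta'w_0\rangle$ are real, because $\langle[\eta,\eta']w_0,w_0\rangle=0$. So a real orthonormal basis $(e_i)$ of $\fm w_0$ is a unitary basis of $\fh w_0$. Minimizing in $\eta$, we get up to terms of order three
\[
\rho_1(q_0,n)=|w_0+n|^2-2\sum_i(\re\langle n,e_i\rangle)^2 .
\]
The Levi form is $|n|^2-\sum_i|\langle n,e_i\rangle|^2$. It is positive definite on $N$, since $N\cap\fh w_0=0$. Thus $\rho_1$ is a potential.

The map $\fm\times H_1\to K\backslash H$, $(\eta,\ell)\mapsto Ke^\eta\ell$, is a submersion near $(0,1)$. It pulls the function $Kg\mapsto\sigma(q,g(w_0+n))$ back to $\Psi(q,\ell n,\eta)$. So $e^\eta(w_0+n)$ is critical if and only if the derivatives of $\Psi(q,\ell n,\eta)$ in $\eta$ and in $\ell$ vanish at $\ell=1$. The first condition says that $\eta=\xi(q,n)$. Given this, the chain rule shows that the second says that $n$ is critical for $\rho_1(q,\cdot)$.
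\end{proof}

\begin{proof}[Proof of Theorem \ref{FD}]
We argue by induction on $\dim H$. If $v''\equiv0$, then $v$ is admissible and is fixed by $H$, and there is nothing to prove. Assume that $v''\not\equiv0$.

(1) Acting by a constant element of $H$, we may assume that $w_0$ is minimal for $|\cdot|^2$. Acting by an analytic germ, we may assume that $v=(v',f(w_0+n))$ with $n$ admissible. Put $q(s)=(p(s),v'(s),f(s))$. By induction there is a real analytic $\ell:S\to H_1$ such that $\ell n$ is critical for $\rho_1(q,\cdot)$. Note that $\ell n$ vanishes at $s_0$. Set
\[
g=e^{\xi(q,\ell n)}\ell .
\]
By Lemma \ref{L2}, the vector $g(w_0+n)$ is critical for $\sigma(q,\cdot)$. By Lemma \ref{L1}, $gv$ is critical for $\rho(p,\cdot)$ wherever $f\neq0$. Where $f=0$, it is fixed by $H$ and so is critical as well.

(2) Acting by a constant, we may assume that $g_j\to1$. We first write $v''=fw$ with $w_0=w(s_0)\ne0$ and $f(s_j)\ne0$. In case (a), take for $f$ a power of the coordinate. In case (b), $|v''|$ is comparable to the largest singular value of $L_v$, because $v''\mapsto L_{v''}$ is injective on $V''$. So it is comparable to a monomial $f$. A real analytic function bounded by a multiple of $f$ is divisible by $f$, and this gives $w$.

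By Lemma \ref{L1}, $g_jw(s_j)$ is critical for $\sigma(q(s_j),\cdot)$. In the limit, $w_0$ is minimal for $|\cdot|^2$, so its orbit is closed. Acting by the germ in (\ref{wn}), we may assume that $w=w_0+n$, and still $g_j\to1$. Write $g_j=u_je^{\eta_j}\ell_j$ with $u_j\in K$, $\eta_j\to0$ in $\fm$ and $\ell_j\to1$ in $H_1$. By Lemma \ref{L2}, $\ell_jn(s_j)$ is critical for $\rho_1(q(s_j),\cdot)$.

In case (b), formula (\ref{Smith}) shows that each singular value of $L_n$ is comparable to a quotient of monomials. Such a quotient is a monomial if it is bounded. So in both cases $n$ satisfies the hypotheses for $H_1$, and it is admissible by induction.
\end{proof}

\section{Harmonic metrics in families}\label{S4}

\subsection{Reduction to the Hodge slice}

We return to the notation of Section \ref{S2}, and apply Section \ref{S3} to the action of $H^0$ on the harmonic one-forms. Let $\fm$ now be the space of hermitian sections of $\fg_P$ which are $L^2$-orthogonal to $\fh$.

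\begin{Proposition}\label{LS}
Let $\lambda_0\in\C$. There are a potential $\rho(\lambda,v)$ on $V$ and a real analytic map $\xi(\lambda,v)\in\fm$, with $\xi(\lambda,0)=0$, with the following property. For $(\lambda,v,\eta)$ near $(\lambda_0,0,0)$ and $\eta\in\fm$, we have $m_\lambda(e^\eta\cdot\kappa(v))=0$ if and only if $\eta=\xi(\lambda,v)$ and $v$ is critical for $\rho(\lambda,\cdot)$.
\end{Proposition}

\begin{proof}
Put $\Psi(\lambda,v,\eta)=\|\kappa(v)\|^2+\Dd_\lambda(\kappa(v),e^\eta)$. By (\ref{Don}), its $L^2$ gradient in $\eta$ is the projection to $\fm$ of
\[
\frac{\sinh(\ad\,\eta)}{\ad\,\eta}\;m_\lambda(e^\eta\cdot\kappa(v)).
\]
This is a real analytic map with values in the $L^2_{d-1}$ completion of $\fm$. By (\ref{KI}), its derivative in $\eta$ at $v=0$, $\eta=0$ is $4(1+|\lambda|^2)(D'')^*D''$, which is an isomorphism. The analytic implicit function theorem gives a unique small zero $\xi(\lambda,v)$, and it is $K$-equivariant. Define $\rho(\lambda,v)=\Psi(\lambda,v,\xi(\lambda,v))$. Since $V$ is orthogonal to the image of $\DD_\lambda$, we have $m_\lambda(\kappa(v))=O(|v|^2)$. So $\xi=O(|v|^2)$ and $\rho=\|v\|^2+O(|v|^3)$, and $\rho$ is a potential.

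The group $H^0$ acts linearly on $\Omega^1$, so $\Dd_\lambda(a,\ell)=\|\ell a\|^2-\|a\|^2$ for $\ell\in H^0$. By the cocycle identity, for $\ell$ near $1$,
\[
\|\kappa(v)\|^2+\Dd_\lambda(\kappa(v),e^\eta\ell)=\Psi(\lambda,\ell v,\eta).
\]
The map $(\eta,\ell)\mapsto(e^\eta\ell)^*h_0$ is a submersion to the space of metrics near $(0,1)$, and the critical points of $\Dd_\lambda(\kappa(v),\cdot)$ are the zeros of $m_\lambda$. We conclude as in the last paragraph of the proof of Lemma \ref{L2}.
\end{proof}

Call a family \emph{admissible at $s_0$} if its fiber at $s_0$ is polystable and it has an admissible Kuranishi germ.

\begin{Theorem}\label{HM}
Let $\Ee$ be a family over $S$.
\begin{enumerate}
\item If $\Ee$ is admissible at $s_0$, it has a real analytic family of harmonic metrics near $s_0$.
\item Suppose that $s_j\to s_0$ and that some harmonic metrics on $\Ee_{s_j}$ converge to a metric. Assume one of the following.
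\begin{enumerate}
\item[(a)] $S$ is a complex disc and $s_j\ne s_0$.
\item[(b)] $S$ is a manifold with corners, the $s_j$ are interior points, and the lowest $\dim\operatorname{Aut}\Ee_{s_0}$ singular values of $\Ee_s$ are comparable to monomials in the boundary defining functions.
\end{enumerate}
Then $\Ee$ is admissible at $s_0$, with monomial $f_i$ in case {\rm(b)}.
\end{enumerate}
\end{Theorem}

\begin{proof}
(1) Let $g:S\to H^0$ be given by Theorem \ref{FD}(1) for the potential of Proposition \ref{LS}. Then $e^{\xi(\lambda,gv)}g$ is a real analytic family of gauge transformations which takes $\kappa(v)$ to a zero of $m_\lambda$.

(2) The limit metric is harmonic for $\Ee_{s_0}$, and we take it as $h_0$. In the gauge of Proposition \ref{slice}(2), the given metrics still converge to $h_0$. So they have the form $(e^{\eta_j}\ell_j)^*h_0$, with $\eta_j\to0$ in $\fm$ and $\ell_j\to1$ in $H^0$. By Proposition \ref{LS}, $\ell_jv(s_j)$ is critical for $\rho(\lambda(s_j),\cdot)$. Now apply Theorem \ref{FD}(2), using (\ref{fact}) in case (b).
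\end{proof}

\subsection{Families over a disc}

The following example in rank two shows the role of the higher order conditions.

\begin{Example}\label{Ex}
Let $L$ be a line bundle of degree zero with $L^2$ nontrivial. Choose nonzero harmonic $(0,1)$-forms $\beta_\pm$ with values in $L^{\pm2}$, and integers $1\le a<b$. On $L\oplus L^{-1}$, consider the family with zero Higgs field and
\[
\bp_t=\begin{pmatrix}\bp_L&t^a\beta_+\\ t^b\beta_-&\bp_{L^{-1}}\end{pmatrix}.
\]
Here $H=\C^*$ and $v=(t^a\beta_+,t^b\beta_-)$. All these orbits are closed, so all fibers near $0$ are polystable. However, $w_0=(\beta_+,0)$ lies in the null cone. Correspondingly, $L$ is invariant modulo $t^{a+1}$ and has no invariant complement. By Theorem \ref{MT2}, the harmonic metrics have no convergent subsequence as $t\to0$. After the base change $t=s^2$, a meromorphic diagonal gauge transformation gives the admissible germ $s^{a+b}(\beta_+,\beta_-)$.
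\end{Example}

\begin{proof}[Proof of Theorem \ref{MT2}]
Clearly (1) implies (2). By Theorem \ref{HM}, (2) implies admissibility, which implies (1). Now let $G=\SL(n,\C)$.

\emph{(1) implies (3).} The central fiber is polystable. Let $F$ be an invariant subbundle of degree zero of $\Ee/t^k\Ee$. Extend it to a family $F_t$ of smooth subbundles, holomorphic in $t$. The orthogonal projection $\pi(t,\bar t)$ onto $F_t$ for the harmonic metric is real analytic in $t$. Let $a_+$ and $a_-$ be the components of the $\lambda$-connection $\DD(t)$ which map $F_t^\perp$ to $F_t$ and $F_t$ to $F_t^\perp$. Then $a_-=O(|t|^k)$.

The pairing of the moment map with $\pi$ is $2(\|a_+\|^2-\|a_-\|^2)$ plus a multiple of $\deg F$; this is the Chern--Weil formula. Since the metric is harmonic and $\deg F=0$, we get $\|a_+\|=\|a_-\|$. Hence $[\DD(t),\pi(t,\bar t)]=O(|t|^k)$, and all its Taylor coefficients of total degree less than $k$ vanish. As $\DD(t)$ and $F_t$ are holomorphic in $t$, we may set $\bar t=0$. Then $\pi(t,0)$ is a projection onto $F_t$ which commutes with $\DD(t)$ modulo $t^k$. Its kernel is an invariant complement.

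\emph{(3) implies admissibility.} The fiber $\Ee_0$ is polystable, so there is a Kuranishi germ $v$. Follow the definition of admissibility, taking for each $f_i$ a power of $t$. This can only fail if, at some stage, the vector $w_0$ has a non-closed orbit under the group $H_i$ acting at that stage. Suppose that this happens. After acting by a holomorphic germ in $H^0$, we have
\[
v=u+t^ew,\qquad w(0)=w_0,\qquad e\geq1,
\]
where $u(t)$ collects the terms from the previous stages and is fixed by $H_i$. By the Hilbert--Mumford criterion \cite{Ke}, there is a one-parameter subgroup $\chi$ of $H_i$ such that $w_\infty=\lim_{z\to0}\chi(z)w_0$ exists and has a closed orbit. In particular,
\begin{equation}\label{jump}
\dim\ker L_{w_\infty}>\dim\ker L_{w_0}\qquad\text{on }\fh_i .
\end{equation}

Work modulo $t^{e+1}$. Then $v$ has only nonnegative weights for $\chi$, and so does $\kappa(v)$ by equivariance. The weight zero part of $\kappa(v)$ is $\kappa(v_\infty)$, where $v_\infty=u+t^ew_\infty$. Thus the weight filtration of $\chi$ is an invariant filtration of $\Ee/t^{e+1}\Ee$, and its associated graded is the family defined by $v_\infty$. The terms of the filtration are direct summands of $\Ee_0$, so they have degree zero. By (3) the filtration splits, and $v$ and $v_\infty$ define isomorphic families over $\C[t]/(t^{e+1})$.

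By (\ref{fact}), the traceless endomorphisms of these two families are the kernels of $L_v$ and $L_{v_\infty}$ on $\fh[t]/(t^{e+1})$. By (\ref{Smith}), the two matrices are equivalent to $A\oplus t^eL_{w_0}$ and $A\oplus t^eL_{w_\infty}$, with the same diagonal matrix $A$. By (\ref{jump}) their kernels have different dimensions, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT3}]
Use the local model $\C\times Z\git H$ at $\gamma(0)$. After a base change, the second component of $\gamma$ lifts to $Z\git H^0$. After another one, Lemma \ref{arcs} lifts it to an admissible germ $v$ in $V$. By Theorem \ref{FD}(1) for the potential $\|v\|^2$, the orbit of $v(t)$ contains a minimal vector, so it is closed. The closed orbit over a point of $Z\git H^0$ lies in $Z$. Hence $v(t)\in Z$, and Theorem \ref{HM}(1) applies to the family $\DD_{\lambda(t)}+\kappa(v(t))$.

For uniqueness, let $\Ee$ and $\Ee'$ be two such families of vector bundles. Their fibers are polystable, hence isomorphic, and hence isometric for the given metrics. The spaces $\operatorname{Hom}(\Ee_t,\Ee'_t)$ are the kernels of a holomorphic family of operators with injective symbol. For small $t\neq0$ they are therefore the fibers of a holomorphic vector bundle $\mathcal K$ on a disc, which is a subbundle of the trivial bundle whose fiber is the space of all bundle maps. Choose isometries in $\mathcal K_{t_j}$ with $t_j\to0$. They are bounded, so a subsequence converges to an element of $\mathcal K_0$, which is again an isometry. A holomorphic section of $\mathcal K$ through this element is an isomorphism near $0$. Its determinant is a nonvanishing holomorphic function of $t$, and we divide by an $n$th root of it.
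\end{proof}

The proof of Theorem \ref{MT2} does not use the moduli space, and it extends to higher dimension.

\begin{Theorem}\label{Kahler}
Let $\Ee$ be a holomorphic family, over a disc, of holomorphic vector bundles or Higgs vector bundles on a compact K\"ahler manifold. Then conditions {\rm(1)} and {\rm(2)} of Theorem \ref{MT2} for Hermitian--Einstein metrics are equivalent to the following: $\Ee_0$ is polystable and, for every $k$, every invariant subbundle of $\Ee/t^k\Ee$ with the same slope as $\Ee_0$ has an invariant complement.
\end{Theorem}

\begin{proof}
Take $\lambda=0$ and $G=\mathsf{GL}(n,\C)$, and let $h_0$ be a Hermitian--Einstein metric on $\Ee_0$ \cite{UY,Si1}. Up to a constant factor, $m_0$ is now $i\Lambda(F+[\Phi,\Phi^*])-c$, where $c$ is the Einstein constant. It is the moment map on all of $\Omega^1$, and (\ref{Don}) holds. The group $H$ is reductive and commutes with $D''$ and its adjoint. So (\ref{kappa}) defines an equivariant map on the $D''$-harmonic one-forms, and Kuranishi's theorem provides the germ $v$ of Proposition \ref{slice}(2). The Kuranishi space need not be a quadratic cone, but its equations are not used in (\ref{fact}), in Proposition \ref{LS} or in Theorem \ref{HM}. In the Chern--Weil formula, $\deg F$ is replaced by $\deg F-\mu(\Ee_0)\operatorname{rk}F$, where $\mu$ is the slope, and direct summands of $\Ee_0$ have slope $\mu(\Ee_0)$. With these changes the proof of Theorem \ref{MT2} applies word for word.
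\end{proof}

\section{The resolved correspondence}\label{S5}

\subsection{Extension to the blow-ups}

We first relate admissibility to Kirwan's construction.

\begin{Lemma}\label{Kirwan}
\leavevmode
\begin{enumerate}
\item The stack $\tM_\Hod$ is smooth over $\C$, and the complement of the stable locus is a relative normal crossing divisor. The construction commutes with restriction to a fiber.
\item Let $\Ee$ be a family over $S$ which is stable on a dense subset. It lifts to $\tM_\Hod$ near $s_0$ if and only if it is admissible at $s_0$. The lift is unique, and $f_1,\dots,f_r$ are the pull-backs of local equations for the branches of the divisor through the image of $s_0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) We claim that at every stage the local models have the form $B\times Z$, up to factors coming from the torsors in (\ref{chart}). Here $Z$ is the zero fiber of the quadratic moment map of a symplectic representation $V$, and $B$ is smooth with trivial action of the identity component of the stabilizer. Moreover, $\lambda$ and the equations of the previous exceptional divisors are part of a coordinate system on $B$.

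At the first stage this is Proposition \ref{slice}. In general $Z=V'\times Z''$, where $Z''\subset V''$ is a cone. So the strict transform in (\ref{chart}) is the quotient by $\C^*$ of the set of $(b,v',f,w)$ with $w\in Z''$ outside the null cone, and the new exceptional divisor is $f=0$. By the symplectic slice theorem \cite{Lo,Ma}, near a closed orbit $Hw_0$ the space $Z''$ is induced from the zero fiber of the quadratic moment map of a symplectic representation of the stabilizer of $w_0$. This proves the claim at the next stage, with $v'$ and $f$ added to the coordinates on $B$. At the last stage the stabilizers are finite, so $Z$ is a vector space, and (1) follows.

(2) Observe first that a point of $\tM_\Hod$ maps to a closed point at every stage. Indeed, a non-closed point is represented by a nonzero vector in the null cone of the slice at the closed point in its closure. The stabilizer there has positive dimension, so that closed point is eventually blown up, and at that step the vector is removed.

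Now let $v$ be a Kuranishi germ. By (\ref{chart}), it lifts through the step which blows up the origin exactly when $v''=fw$ with $w_0=w(s_0)$ outside the null cone. Such a lift lies in the strict transform and is unique, because the stable fibers are dense and lie outside the center. The lifted point is closed exactly when the orbit of $w_0$ is closed.

In that case a slice at the new point is given by $v'$, $f$ and $n\in N$, modulo the scaling action. Since $w_0$ is outside the null cone, the identity component of the new stabilizer is $H_1$. This group fixes $v'$, $f$ and the direction of scaling. So the next center is defined by the vanishing of the component $n''$ of $n$. By induction, the conditions for lifting through all the steps are those in the definition of admissibility, and $f_i$ is the equation of the $i$th exceptional divisor that we meet.
\end{proof}

A chart of $\hM_\Hod$ is obtained from a chart of $\tM_\Hod$ by writing $f_i=r_ie^{i\theta_i}$ with $r_i\geq0$. A real analytic map from a manifold with corners to $\tM_\Hod$ lifts to $\hM_\Hod$ if each $f_i$ pulls back to a monomial in the boundary defining functions times a nonvanishing function. Indeed, $|f_i|$ and $f_i/|f_i|$ then extend real analytically from the interior.

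\begin{proof}[Proof of Theorem \ref{MT}]
(1) By Lemma \ref{Kirwan}, the universal family on any chart of $\tM_\Hod$ is admissible at every point. By Theorem \ref{HM}(1), it locally has real analytic harmonic metrics. Harmonic metrics are unique on the stable locus, which is dense, so these local families glue.

(2) Let $S$ be a chart of $\hM_\Hod$ or of $\hM_\sH\times\C$, centered at $s_0$, with boundary defining functions $r_i$. By (1) and (\ref{ab}), it carries a real analytic family of harmonic bundles $(D''_s,D'_s)$. The family pulled back from $\tM_\Hod$ or $\tM_\sH$ is $D''_s+\lambda_1(s)D'_s$, where $\lambda_1$ is the coordinate $\lambda$ in the first case and is zero in the second. Let $\lambda_2$ be zero in the first case and the coordinate on $\C$ in the second. We show that the family $D''_s+\lambda_2(s)D'_s$ lifts to $\hM_\Hod$.

The first family is admissible with $|f_i|=r_i$. By (\ref{fact}) and (\ref{Smith}), its lowest singular values are comparable to the monomials $r_1\cdots r_i$. By (\ref{KI}), the singular values of $D''_s+\lambda D'_s$ depend on $\lambda$ only through bounded factors, and the automorphism group at $s_0$ does not depend on $\lambda$. So the second family satisfies hypothesis (b) of Theorem \ref{HM}(2). It also has continuous harmonic metrics, by construction. Therefore it is admissible, and its functions $f_i$ are monomials in the $r_i$. By Lemma \ref{Kirwan}(2) it lifts to $\tM_\Hod$, and then to $\hM_\Hod$.

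These lifts are unique, so they glue to real analytic maps
\[
\hM_\sH\times\C\longrightarrow\hM_\Hod,\qquad \hM_\Hod\longrightarrow\hM_\sH\times\C ,
\]
where the second component of the second map is $\lambda$. Each composition is a lift of the universal family, so it is the identity by uniqueness. On the stable locus the first map is $\tau$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{forms}]
On a chart of $\tM_\sH$ or $\tM_\dR$, apply a real analytic gauge transformation which makes the harmonic metric constant. By (\ref{ab}), we get a real analytic map $b$ from the chart to the solutions of Hitchin's equations in $\Omega^1$. The pull-backs by $b$ of the three constant K\"ahler forms are real analytic. On the stable locus they are the K\"ahler forms of the quotient. The metric is determined by the K\"ahler form of the given complex structure and by that complex structure, which extends to the chart. Finally, the energy and the holonomy are real analytic functions of $b$.
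\end{proof}

\subsection{Conformal limits}

The group $\C^*$ acts on $\Mm_\Hod$ by $z\cdot(\lambda,\bp_E,\nabla)=(z\lambda,\bp_E,z\nabla)$. For $|z|=1$, the Higgs fields $\Phi$ and $z\Phi$ have the same harmonic metrics. Together with (\ref{tau}) and (\ref{DR}), this gives
\begin{equation}\label{equiv}
\tau(z\cdot x,z\lambda)=z\cdot\tau(x,\lambda),\qquad [D_{R,\hbar}]=(R\hbar)^{-1}\cdot\tau(R\cdot x,R\hbar).
\end{equation}
Once analyticity is known, the limits follow from this symmetry by comparing Taylor coefficients. Arguments by symmetry and analyticity were used on the Hitchin section in \cite{DFKMMN}.

\begin{proof}[Proof of Corollary \ref{MT4}]
Let $x=[(\bp,\Phi)]$. By properness of the Hitchin map, $t\mapsto t\cdot x$ extends holomorphically to $t=0$, and its value there is a fixed point. Let $m$ be given by Theorem \ref{MT3}, and put $\Theta(t,\lambda)=\tau(t^m\cdot x,\lambda)$. This map classifies a family $D''_t+\lambda D'_t$ which is real analytic in $t$ and holomorphic in $\lambda$. The gauge fixing in Proposition \ref{slice} is holomorphic. So for every holomorphic function $\varphi$ near $\Theta(0,0)$ we have a convergent expansion
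\[
\varphi(\Theta(t,\lambda))=\sum_{a,b,j\geq0}c_{abj}\,t^a\,\bar t^{\,b}\lambda^j .
\]

The fixed point $\Theta(0,0)$ has a $\C^*$-equivariant affine \'etale neighborhood $U$ \cite{AHR}. Near the origin, $\Theta$ lifts uniquely to $U$, and the lift satisfies
\begin{equation}\label{sym}
\Theta(zt,z^m\lambda)=z^m\cdot\Theta(t,\lambda)\qquad(|z|=1).
\end{equation}
Embed $U$ as a closed subvariety of an affine space by finitely many eigenfunctions, and let $\varphi$ be one of them, of weight $k$. By (\ref{sym}), $c_{abj}=0$ unless $a-b+mj=mk$. For small $t>0$ and $R=t^m$, it follows that
\[
\varphi\big((\hbar t^m)^{-1}\cdot\Theta(t,\hbar t^m)\big)
=\sum c_{abj}\,\hbar^{j-k}\,t^{a+b+mj-mk}
=\sum c_{abj}\,\hbar^{j-k}\,t^{2b}.
\]
This is a convergent power series in $t^2=R^{2/m}$. These series define a holomorphic map from a disc to $U$, on which $\lambda=1$. By (\ref{equiv}), its image in $\Mm_\dR$ is $[D_{R,\hbar}]$ for small $R>0$.

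Now let $\Phi$ be nilpotent. Then $t\mapsto t^{-1}\cdot x$ extends holomorphically to $t=0$, and Theorem \ref{MT3} gives a real analytic family of harmonic bundles representing $t^{-m}\cdot x$ for some $m$. Following \cite{AG}, we pass to the conjugate surface $\bar X$. The triples
\[
\Theta(t,\lambda)=[(\lambda,\ \partial_t+\lambda\Phi_t,\ \lambda\bp_t+\Phi_t^*)]
\]
are $\lambda$-connections on $\bar X$. They are real analytic in $t$ and holomorphic in $\lambda$, and they again satisfy (\ref{sym}). For $R=t^{-m}$, the flat connection underlying $(\hbar^{-1}t^m)^{-1}\cdot\Theta(t,\hbar^{-1}t^m)$ is $D_{R,\hbar}$. The de Rham moduli spaces of $X$ and $\bar X$ are both biholomorphic to the character variety. So the same argument, with $\hbar^{-1}$ in place of $\hbar$, shows that $[D_{R,\hbar}]$ is a holomorphic function of $R^{-2/m}$. Finally, replace the two values of $m$ by a common multiple.
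\end{proof}

\end{document}
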